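# The pro-ℓ Grothendieck conjecture in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let ℓ ≠ p be primes. We prove that a hyperbolic curve over a finite field of characteristic p is determined, up to Frobenius twist, by the Galois action on its pro-ℓ fundamental group, and that every Galois-compatible isomorphism of such groups is geometric. The same holds for non-isotrivial curves over finitely generated fields of characteristic p. We also prove that a global function field is determined by its geometrically pro-ℓ Galois group. This answers questions of Saïdi and Tamagawa.

## 1. Introduction

Hess and Massierer [HM] develop the prime-to-p class field theory of a global function field from Kummer theory and the evaluation of functions. The p-part requires different methods. We show that iterated Kummer theory at a single prime ℓ already determines class field theory modulo p, and that the latter determines the field.

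### Results

Let k be a field of characteristic p with algebraic closure $\bar k$, and let Σ be a set of primes. For a hyperbolic curve U over k, let $\Delta_U$ be the maximal pro-Σ quotient of the tame fundamental group of $U_{\bar k}$. The corresponding quotient $\Pi_U$ of the tame fundamental group of U fits into
$$1\to\Delta_U\to\Pi_U\to G_k\to1 .$$
It acts on the universal pro-Σ tame cover $\tilde U$ of $U_{\bar k}$. Let Fr be the p-th power automorphism of $\bar k$.

**Theorem A.** *Let k be finitely generated over $\mathbf F_p$, and let Σ contain a prime ℓ ≠ p; for example, Σ = {ℓ}. Let U, V be hyperbolic curves over k. If k is infinite, assume that $U_{\bar k}$ cannot be defined over $\bar{\mathbf F}_p$. Then for every isomorphism $\alpha:\Pi_U\to\Pi_V$ over $G_k$ there is an isomorphism of schemes $\beta:\tilde U\to\tilde V$ with*
$$\alpha(g)=\beta g\beta^{-1}\qquad(g\in\Pi_U).$$
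*It lies over a power $\mathrm{Fr}^e$. If k is finite, then $e\in\hat{\mathbf Z}$ and β is determined by e. If k is infinite, then $e\in\mathbf Z$ and the pair (e, β) is unique. In particular, over the perfection of k, the curve V is isomorphic to a Frobenius twist of U.*

Compatibility with $G_k$ cannot be dropped. If k is finite and Σ = {ℓ}, then after a finite extension of k the group $\Pi_U$ has the direct factor $\prod_{r\ne\ell}\mathbf Z_r$, whose nontrivial automorphisms are not geometric. For function fields no such condition is needed.

For a global function field K with constant field F, let $\tilde K$ be the maximal pro-Σ Galois extension of $K\bar F$.

**Theorem B.** *Let K, K′ be global function fields, and let Σ be a nonempty set of primes containing neither characteristic. Every isomorphism of profinite groups $\mathrm{Gal}(\tilde K/K)\to\mathrm{Gal}(\tilde K'/K')$ is induced by a unique field isomorphism $\tilde K\to\tilde K'$ carrying K onto K′.*

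### Previous results

Uchida [U] proved the analogue of Theorem B for absolute Galois groups. When Σ is the set of all primes, Theorem A is due to Tamagawa [T] and Mochizuki [M2] over finite fields, and to Stix [S] over infinite fields. In characteristic zero the pro-ℓ statement is a theorem of Mochizuki [M1], proved by p-adic Hodge theory.

Over finite fields, Saïdi and Tamagawa treated the set of all primes other than p [ST1]. They then treated sets Σ satisfying largeness conditions that no finite set satisfies [ST2, ST3]. Tsujimura [Ts] treated cofinite Σ over finitely generated fields. Yamaguchi [Y] recently reconstructed curves over finite fields from metabelian quotients, retaining the geometric abelianization at all primes.

The case Σ = {ℓ} is stated as open, for both curves and function fields, in [ST3, Remark 0.3(ii)]. Theorems A and B settle it. Theorem B also answers [ST2, Question 2] for every nonempty Σ.

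### Method

An isomorphism of pro-ℓ groups transports ℓ-adic representations with pro-ℓ image. We apply it to pullbacks of one hypergeometric representation. The crystalline companions of these representations have slope filtrations, which give matching p-adic characters of the two *full* Galois groups (§4). All Artin–Schreier characters are obtained from these (§§3, 5). Class field theory modulo p then matches logarithmic differentials, and their ratios recover addition (§2). Hoshi's cuspidalization theorem allows us to pass from fields to curves (§§6, 7).

Throughout, $\mathrm{Fr}_v$ is a geometric Frobenius element at a place v, and degrees of places are taken over the constant field. We put $\wp(h)=h^p-h$ and
$$\mathrm{AS}(K)=\mathrm{Hom}(G_K,\mathbf F_p)=K/\wp K,$$
and write $\chi_h$ for the character defined by $h\in K$. To form L-functions we fix an embedding $\mathbf F_p\to\mathbf C^\times$.

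## 2. Class field theory modulo p determines the field

**Theorem 2.1.** *Let K, K′ be global function fields of characteristic p, and let φ be a degree-preserving bijection between their places. Suppose there is a group isomorphism $\mathrm{AS}(K)\to\mathrm{AS}(K')$, $\chi\mapsto\chi'$, with the following property. For every place v, χ is unramified at v if and only if χ′ is unramified at φv, and in that case $\chi(\mathrm{Fr}_v)=\chi'(\mathrm{Fr}_{\varphi v})$. Then φ is induced by a unique field isomorphism K → K′.*

For the corresponding statement using characters of all orders, see [CdS].

*Proof.* The two fields have the same zeta function. Hence they have the same genus g, and their constant fields F, F′ have the same size.

**Step 1: local groups.** Let $C_K$ be the idele class group. By class field theory, the compact group $C_K/C_K^p$ is dual to AS(K). So there is an isomorphism
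$$\Psi:C_K/C_K^p\to C_{K'}/C_{K'}^p,\qquad \chi'\circ\Psi=\chi .$$
The group $W_v=K_v^\times/K_v^{\times p}$ embeds in $C_K/C_K^p$. Indeed, the dual map $K/\wp K\to K_v/\wp K_v$ is onto, because $\wp K_v$ contains the maximal ideal $\mathfrak m_v$.

The image of $\mathcal O_v^\times$ is the annihilator of the characters unramified at v, so Ψ carries it onto the image of $\mathcal O_{\varphi v}^\times$. By the condition on Frobenius values, Ψ carries a uniformizer at v to a uniformizer at φv. Thus Ψ restricts to isomorphisms $\Psi_v:W_v\to W_{\varphi v}$.

**Step 2: conductors.** Let $a_v(\chi)$ be the conductor exponent. It is 0 if χ is unramified at v and at least 2 otherwise. It equals 2 if $\chi=\chi_h$ and h has a simple pole at v. If χ is ramified somewhere, its L-function is a polynomial of degree $2g-2+\sum_w a_w(\chi)\deg w$. Since χ and χ′ have the same L-function,
$$\sum_w\bigl(a_w(\chi)-a_{\varphi w}(\chi')\bigr)\deg w=0. \tag{1}$$

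Fix v and a ramified character of $W_v$, given by $h_v\in K_v$. By Riemann–Roch there is $h\in K$ with $h-h_v\in\mathfrak m_v$ and with at most simple poles away from v: allow poles along a reduced divisor of large degree. For $\chi=\chi_h$ and $w\ne v$ we have $a_w(\chi)\le a_{\varphi w}(\chi')$. So (1) gives $a_v(\chi)\ge a_{\varphi v}(\chi')$.

By symmetry, $\Psi_v$ preserves the conductors of all local characters. It therefore preserves the images of the groups $1+\mathfrak m_v^j$ for $j\ge1$.

For $a\in K_v^\times$ and $j\ge1$,
$$a\in(1+\mathfrak m_v^j)K_v^{\times p}\iff\mathrm{ord}_v(da/a)\ge j-1 .$$
The forward implication is clear. For the converse, note that $da/a$ has order −1 if $p\nmid\mathrm{ord}_v a$. Otherwise a is either a p-th power, or a p-th power times $1+c\pi^i+\cdots$ with $c\ne0$ and $p\nmid i$. In the last case $da/a$ has order $i-1$.

Consequently $\Psi_v$ preserves the order of $da/a$.

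**Step 3: logarithmic differentials.** Let $a\in K^\times$. Choose an idele b of K′ whose component at φv represents $\Psi_v(a)$. For every χ, the reciprocity law gives
$$\chi'(b)=\sum_v\chi|_{W_v}(a)=0 .$$
Hence b is the product of some $a'\in K'^\times$ and the p-th power of an idele. The rule $\omega=da/a\mapsto\omega'=da'/a'$ is a well-defined *additive* map on logarithmic differentials. By Step 2, if $\omega\ne0$ then $\omega'\ne0$ and
$$\operatorname{div}\omega'=\varphi(\operatorname{div}\omega). \tag{2}$$

**Step 4: addition.** Let $u\in K\setminus K^p$, and put
$$\omega_0=d\log(u-1),\qquad\omega_1=d\log\frac{u-1}{u}.$$
Then $\omega_0/\omega_1=u$ and $(\omega_0-\omega_1)/\omega_1=u-1$. By additivity and (2), the function $u^*=\omega_0'/\omega_1'$ satisfies
$$\operatorname{div}u^*=\varphi(\operatorname{div}u),\qquad\operatorname{div}(u^*-1)=\varphi(\operatorname{div}(u-1)). \tag{3}$$
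Taking p-th powers repeatedly, we find such a $u^*$ for every nonconstant u.

By (3) and symmetry, φ identifies the groups of principal divisors. It thus gives a group isomorphism
$$\theta:K^\times/F^\times\to K'^\times/F'^\times .$$
These groups are the projective spaces of the vector spaces K and K′. Any three distinct collinear points can be written $[b],[bu],[b(u-1)]$. By (3), their images are collinear. The same holds for $\theta^{-1}$.

We conclude with the fundamental theorem of projective geometry, following Bogomolov, Pop and [ST2]. It shows that θ is induced by a semilinear bijection β: K → K′, which we normalize by β(1) = 1. For $a\ne0$, the semilinear maps $x\mapsto\beta(ax)$ and $x\mapsto\beta(a)\beta(x)$ induce the same projective map and agree at 1. So they are equal, and β is a field isomorphism. It induces φ because $\operatorname{div}\beta(a)=\varphi(\operatorname{div}a)$.

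**Uniqueness.** An automorphism of K fixing every place sends each $a\ne0$ to $c_aa$ with $c_a\in F^\times$. For nonconstant a, the relation $c_aa+1=c_{a+1}(a+1)$ forces $c_a=1$. So the automorphism is the identity. ∎

## 3. Generating Artin–Schreier classes

**Proposition 3.1.** *Let $w\in\bar{\mathbf F}_p(t)$ be nonzero modulo $\wp\bar{\mathbf F}_p(t)$. Then there are $\gamma_1,\dots,\gamma_n\in\mathrm{PGL}_2(\bar{\mathbf F}_p)$, not necessarily distinct, and $h\in\bar{\mathbf F}_p(t)$ such that*
$$t=\sum_i w(\gamma_i(t))+h^p-h .$$

*Proof.* Put $A=\bar{\mathbf F}_p(t)/\wp\bar{\mathbf F}_p(t)$, and write $t_a=t-a$ and $t_\infty=1/t$. By partial fractions, each class has a unique *reduced* representative
$$\sum_{a\in\mathbf P^1}\ \sum_{i>0,\ p\nmid i}c_{a,i}\,t_a^{-i}.$$
Let $A_m$ be the subgroup of classes for which only $i\le m$ occur. It is stable under $\mathrm{PGL}_2$.

Let M be the subgroup generated by the $\mathrm{PGL}_2$-translates of w, and let m be minimal with $M\cap A_m\ne0$. Then $p\nmid m$. Choose a nonzero element of $M\cap A_m$. After moving its poles away from ∞, its image in $A_m/A_{m-1}$ is
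$$\bar w=\sum_{a\in T}c_a(t-a)^{-m},$$
with T nonempty and all $c_a\ne0$.

The rational function $R(z)=\sum_{a\in T} c_a(z-a)^{-2m}$ is nonzero. Choose a finite field F containing T, the $c_a$, and some $z\notin T$ with $R(z)\ne0$. Take F so large that its m-th powers span it over $\mathbf F_p$. This is possible because they span a subfield with more than $(|F|-1)/m$ elements.

*Claim.* The element $\bar w$ generates
$$I=\bigoplus_{a\in\mathbf P^1(F)}F\,t_a^{-m}\subset A_m/A_{m-1}$$
as an $\mathbf F_p[\mathrm{PGL}_2(F)]$-module.

Suppose not. The translations $t\mapsto t+b$ with $b\in F$ form a p-group. Hence there is a nonzero translation-invariant $\mathbf F_p$-linear form λ on I that kills the submodule generated by $\bar w$. By invariance it has the shape
$$\lambda\Bigl(\sum_a x_at_a^{-m}\Bigr)=\mathrm{Tr}_{F/\mathbf F_p}\Bigl(b_\infty x_\infty+b_0\sum_{a\in F}x_a\Bigr).$$
For $s\in F^\times$, substitute $z+s/t$ for t. The function $(z+s/t-a)^{-m}$ has its only pole at $-s/(z-a)$, with leading coefficient $(-s)^m(z-a)^{-2m}$. Therefore $\mathrm{Tr}(b_0(-s)^mR(z))=0$ for all s, and $b_0=0$. Next substitute $a+1/(st)$ for t, where $a\in T$. This gives $\mathrm{Tr}(b_\infty c_as^m)=0$ for all s, and $b_\infty=0$. This contradiction proves the claim.

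So some $y\in M\cap A_m$ is congruent to $t^m$ modulo $A_{m-1}$. For every $b\in\bar{\mathbf F}_p$,
$$y(t+b)-y(t)\in M\cap A_{m-1}=0. \tag{4}$$
Hence the reduced representative of y has no finite poles. It is a monic polynomial of degree m.

Suppose $m>1$, and write $m-1=ip^r$ with $p\nmid i$. Expand $y(t+b)-y(t)=\sum_{\nu<m}e_\nu(b)t^\nu$. The $e_\nu$ are polynomials in b, and $e_{m-1}(b)=mb$. The coefficient of $t^i$ in the reduced representative of this difference has $p^r$-th power
$$mb+\sum_{j<r}e_{ip^j}(b)^{p^{r-j}} .$$
This polynomial in b has derivative $m\ne0$, so it does not vanish identically. That contradicts (4). Hence m = 1 and $t=y\in M$. ∎

## 4. A wild character from a pro-ℓ representation

### Slope characters

An isomorphism $\iota:\bar{\mathbf Q}_\ell\to\bar{\mathbf Q}_p$ lets us view Frobenius eigenvalues as p-adic numbers. We use three results about a smooth curve over a finite field.

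* An irreducible lisse $\bar{\mathbf Q}_\ell$-sheaf with determinant of finite order has a crystalline companion: an overconvergent F-isocrystal with $\bar{\mathbf Q}_p$-coefficients having, via ι, the same Frobenius eigenvalues at all closed points (Abe [A]).
* The Newton polygon of a convergent F-isocrystal is constant on a dense open set, and elsewhere lies on or above this generic polygon. On that open set the isocrystal has a slope filtration (Grothendieck and Katz [K1]; see [Ke, §§3–4]).
* Convergent unit-root F-isocrystals correspond to continuous p-adic representations of the fundamental group, compatibly with Frobenius eigenvalues (Katz and Crew [C]).

**Lemma 4.1.** *Let C be a smooth geometrically connected curve over a finite field, and let $\rho:\pi_1(C)\to\mathrm{GL}_2(\bar{\mathbf Q}_\ell)$ be continuous and irreducible. Suppose that at some closed point the two Frobenius eigenvalues have different p-adic valuations. Then there are a dense open $C^\circ\subset C$, a finite extension $E/\mathbf Q_p$, a continuous character $\psi:\pi_1(C^\circ)\to\mathcal O_E^\times$, and $c\in E^\times$ with the following property. At every closed point $x\in C^\circ$ the two valuations differ, and the eigenvalue of smaller valuation is $c^{\deg x}\psi(\mathrm{Fr}_x)$.*

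*Proof.* By class field theory, a twist of ρ by a character of the constant field has determinant of finite order. Take its crystalline companion. The generic Newton polygon has two different slopes, so on a dense open set the first step of the slope filtration has rank one. A constant twist of this step is unit-root, and so comes from a character ψ. The two twists account for c. ∎

### The hypergeometric representation

Let $P=\mathbf P^1\setminus\{0,1,\infty\}$ over a finite field $k_0$ of characteristic p containing $\mu_\ell$. Let ξ be a character of $k_0^\times$ of order ℓ. Let
$$\rho:\pi_1(P)\to\mathrm{GL}_2(\bar{\mathbf Q}_\ell)$$
be given by Katz's hypergeometric sheaf of type (2,2) with characters $(1,1;\xi,\xi)$. By [K2, §8.2 and Theorem 8.4.2], it has these properties.

* It is geometrically irreducible, tame, and pure of weight 3. Its traces over all finite extensions of $k_0$ lie in $\mathbf Z[\mu_{p\ell}]$.
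* Its local monodromy at 0 is a nontrivial unipotent. All local monodromy eigenvalues at 0, 1 and ∞ are ℓ-th roots of unity.

**Lemma 4.2.** *After enlarging $k_0$, the image of ρ is a pro-ℓ group. Every open subgroup of its geometric image contains two nontrivial unipotents with different fixed lines.*

*Proof.* By tameness, the geometric image is topologically generated by local monodromy elements with $g_0g_1g_\infty=1$. Their reductions on a stable lattice are unipotent. If $\bar g_0=1$, they generate an ℓ-group. Otherwise choose a basis in which $\bar g_0=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The equality $\operatorname{tr}(\bar g_0\bar g_1)=2=\operatorname{tr}\bar g_1$ shows that $\bar g_1$ is upper triangular, so again they generate an ℓ-group.

After enlarging $k_0$, the residual arithmetic and geometric images coincide. This proves the first assertion. For the second, irreducibility gives a conjugate of $g_0$ with a different fixed line, and we take powers of these two elements. ∎

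**Lemma 4.3.** *One can choose ι so that Lemma 4.1 applies to ρ. The resulting character ψ has infinite image on the geometric fundamental group.*

*Proof.* Let $\gamma_x$ be the ratio of the two eigenvalues of $\rho(\mathrm{Fr}_x)$. We first show that there are no $N\ge1$ and $b\in\bar{\mathbf Q}_\ell^\times$ with
$$\gamma_x^N=b^{\pm\deg x}\quad\text{for almost all }x. \tag{5}$$
Such a b would be an ℓ-adic unit. By Chebotarev's theorem and continuity,
$$\frac{\operatorname{tr}(\rho(g)^N)^2}{\det\rho(g)^N}=2+b^{\deg g}+b^{-\deg g}\qquad(g\in\pi_1(P)).$$
So the elements of determinant 1 in the geometric image would have only finitely many traces. But for unipotents $u_1,u_2$ as in Lemma 4.2, the elements $u_1^nu_2$ have infinitely many traces. This excludes (5).

The Frobenius eigenvalues are algebraic integers of bounded degree. By purity, they are units away from p, and all conjugates of $\gamma_x$ have absolute value 1. If the two p-adic valuations agreed for every x and every ι, each $\gamma_x$ would be a unit, hence a root of unity of bounded order. This would give (5) with b = 1. So a suitable ι exists.

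Finally, det ρ has finite geometric image. If ψ did too, then suitable powers of both would be characters of the constant field, and (5) would follow. ∎

Fix this ι. Let $A_0\subset\mathcal O_E^\times$ be the geometric image of ψ. Twisting by a character of the constant field and changing c, we may assume that ψ kills an element of degree one. Then the whole image of ψ is $A_0$.

As an infinite closed subgroup of $\mathcal O_E^\times$, the group $A_0$ has a continuous surjection $\kappa:A_0\to\mathbf F_p$. Thus
$$\kappa\circ\psi=\chi_w$$
for some $w\in k_0(t)$ that is nonzero modulo $\wp\bar{\mathbf F}_p(t)$. By Proposition 3.1, there is a finite field $k_1\supset k_0$ with
$$t=\sum_iw(\gamma_i(t))+\wp(h),\qquad\gamma_i\in\mathrm{PGL}_2(k_1),\quad h\in k_1(t). \tag{6}$$
All these choices depend only on p and ℓ.

## 5. Proof of Theorem B

Put $G=\mathrm{Gal}(\tilde K/K)$ and $G'=\mathrm{Gal}(\tilde K'/K')$. Let σ: G → G′ be an isomorphism, and fix ℓ ∈ Σ.

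### Local theory

The places of $\tilde K$ correspond bijectively to their decomposition groups. These are exactly the maximal closed subgroups of G all of whose sufficiently small open subgroups D satisfy $\dim H^2(D,\mathbf F_\ell)=1$ [ST2, Proposition 1.3]. Hence σ induces an equivariant bijection $\tilde\varphi$ between the places of $\tilde K$ and $\tilde K'$, and a bijection φ between those of K and K′.

By class field theory, the image of $\Delta=\mathrm{Gal}(\tilde K/K\bar F)$ in $G^{\rm ab}$ has a subgroup of finite index topologically generated by finite inertia groups. So Δ is the common kernel of all continuous maps $G\to\hat{\mathbf Z}$, and σ preserves it.

It follows that σ preserves the inertia groups $D\cap\Delta$. It also preserves the degree of a place, which is the index of the image of D in $G/\Delta$. Thus K and K′ have the same zeta function, and their constant fields have the same size q, a power of a prime p.

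On $G/\Delta=\hat{\mathbf Z}$, the map σ is multiplication by a unit u. So $\sigma(\mathrm{Fr}_v)\equiv\mathrm{Fr}_{\varphi v}^u$ modulo inertia. Comparing the actions on the ℓ-part of inertia gives $q^{(u-1)\deg v}=1$ in $\mathbf Z_\ell^\times$. Hence the ℓ-component of u is 1. We conclude:

> (∗) If r is a continuous homomorphism from G to a pro-ℓ group and $r'=r\circ\sigma^{-1}$, then r is unramified at v if and only if r′ is unramified at φv. In that case $r(\mathrm{Fr}_v)$ and $r'(\mathrm{Fr}_{\varphi v})$ are conjugate.

### Matching Artin–Schreier characters

Assume for now that F contains $k_1$. Call $\chi'\in\mathrm{AS}(K')$ a *partner* of $\chi\in\mathrm{AS}(K)$ if $\chi'(\mathrm{Fr}_{\varphi v})=\chi(\mathrm{Fr}_v)$ for almost all v. By Chebotarev's theorem a partner is unique. A sum of partners is a partner of the sum.

**Lemma 5.1.** *Every element of AS(K) has a partner.*

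*Proof.* Let $f\in K$ be nonconstant, and let $\rho_f$ and $\psi_f$ be the pullbacks of ρ and ψ along f. By Lemma 4.2, $\rho_f$ is irreducible and has pro-ℓ image. It therefore factors through G.

By (∗), the representation $\rho_f\circ\sigma^{-1}$ is unramified almost everywhere, and it has the same eigenvalues at φv as $\rho_f$ has at v. Apply Lemma 4.1 to it, and compare the eigenvalues of smaller valuation. We obtain a continuous p-adic character ψ′ of $G_{K'}$, unramified almost everywhere, and a constant b with
$$\psi_f(\mathrm{Fr}_v)=b^{\deg v}\psi'(\mathrm{Fr}_{\varphi v})\quad\text{for almost all }v .$$
Then b is a p-adic unit, so we may absorb it into ψ′. By Chebotarev's theorem, ψ′ now takes values in $A_0$. So $\kappa\circ\psi'$ is a partner of $\kappa\circ\psi_f=\chi_{w(f)}$.

Apply this to each $\gamma_i(f)$. By (6), $\chi_f=\sum_i\chi_{w(\gamma_i(f))}$ has a partner. Finally, every constant is a difference of two nonconstant functions. ∎

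By symmetry, taking partners is an isomorphism $\mathrm{AS}(K)\to\mathrm{AS}(K')$.

**Lemma 5.2.** *This isomorphism satisfies the hypothesis of Theorem 2.1 at every place v.*

*Proof.* We use the standard device of twisting away unwanted Euler factors. Given χ, choose a finite set T of at least two places, containing v, outside which χ and χ′ are unramified and have matching Frobenius values.

Since $\mu_\ell\subset K$, Kummer theory and weak approximation give a character η of order ℓ that is unramified at v and ramified on $T\setminus\{v\}$. Put $\eta'=\eta\circ\sigma^{-1}$. The complex characters χη and χ′η′ are ramified on $T\setminus\{v\}$ and on its image, because ℓ ≠ p. By (∗), their Euler factors agree at every place other than v.

Let $E_v$ and $E'_v$ be their inverse Euler factors at v and φv. Then
$$L(\chi\eta,z)\,E_v(z)=L(\chi'\eta',z)\,E'_v(z).$$
By Weil's theorem, both L-functions are polynomials whose zeros have absolute value $q^{-1/2}$. The zeros of $E_v$ and $E_v'$ have absolute value 1. Hence $E_v=E'_v$. Since η and η′ are unramified at v and φv, with the same Frobenius value, the assertion follows. ∎

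### Conclusion

We drop the assumption on F. Let H ⊂ G be an open normal subgroup whose fixed field $K_H$ contains $k_1$. Apply the above to $H\to\sigma H$. By Theorem 2.1, there is a unique isomorphism $\beta_H:K_H\to K'_{\sigma H}$ inducing the bijection of places given by $\tilde\varphi$.

For $g\in G$, the isomorphism $\sigma(g)^{-1}\beta_Hg$ induces the same bijection, so it equals $\beta_H$. By this equivariance and uniqueness, the $\beta_H$ are compatible under restriction. Their union is an isomorphism $\beta:\tilde K\to\tilde K'$ with $\sigma(g)=\beta g\beta^{-1}$, and it carries K onto K′.

Any field isomorphism inducing σ also induces $\tilde\varphi$, and so restricts to every $\beta_H$. This proves Theorem B. ∎

## 6. Proper curves over finite fields

In this section k is finite.

**Proposition 6.1.** *Let Σ = {ℓ}, and let X, Y be smooth proper geometrically connected curves of genus at least 2 over k. Every isomorphism $\alpha:\Pi_X\to\Pi_Y$ over $G_k$ is induced by an isomorphism of schemes $\tilde X\to\tilde Y$.*

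Let $X_n$ be the configuration space of n distinct ordered points of X. Write $\Pi_{X_n}$ for its geometrically pro-ℓ fundamental group and $\Delta_n$ for the geometric part. We use three published results.

**(a)** [MT, Proposition 2.2] The projection $X_{n+1}\to X_n$ gives an exact sequence
$$1\to\Delta_{X\setminus\{x_1,\dots,x_n\}}\to\Delta_{n+1}\to\Delta_n\to1 .$$

**(b)** (Hoshi [H, main theorem]; the case n = 2 is in [M2].) There are isomorphisms $\alpha_n:\Pi_{X_n}\to\Pi_{Y_n}$ over $G_k$, with $\alpha_1=\alpha$. Up to geometric inner automorphisms, they are compatible with the projections forgetting a point and with the natural outer actions of the symmetric groups $\mathfrak S_n$.

**(c)** [ST1, Theorem 1.18; ST3, Theorem 1.8] For hyperbolic curves U, V over k and any Σ containing a prime other than p, every isomorphism $\Pi_U\to\Pi_V$ over $G_k$ preserves the inertia and decomposition groups of cusps.

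By (a) and induction, $\Delta_n$ has trivial centre. Moreover, for every finite ℓ-primary $\Delta_n$-module M,
$$H^*(\Delta_n,M)=H^*_{\text{ét}}(X_{n,\bar k},M). \tag{7}$$
Indeed, dévissage reduces this to $M=\mathbf F_\ell$. That case is standard for hyperbolic curves. It follows in general by induction, comparing the Hochschild–Serre spectral sequence of (a) with the Leray spectral sequence of the projection.

*Proof of Proposition 6.1.* Let $k^{(m)}/k$ be the extension of degree $m!$. Regard $S_m=X(k^{(m)})$ and $S'_m=Y(k^{(m)})$ as reduced divisors defined over k. By the trace formula they have the same degree n, which is positive for large m.

**Step 1: α lifts to an isomorphism $\Pi_{X\setminus S_m}\to\Pi_{Y\setminus S'_m}$.**

Put $B=X_n/\mathfrak S_n$ and $E=X_{n+1}/\mathfrak S_n$, where $\mathfrak S_n$ permutes the first n points. Let $\Pi_B$ and $\Pi_E$ be the quotients of their fundamental groups that are extensions of $\mathfrak S_n\times G_k$ by $\Delta_n$ and $\Delta_{n+1}$. Use primes for the corresponding objects attached to Y.

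An extension by a group with trivial centre is determined by its outer action. So (b) gives an isomorphism $\Pi_E\to\Pi_{E'}$ over $\mathfrak S_n\times G_k$, which induces an isomorphism $\alpha_B:\Pi_B\to\Pi_{B'}$. After an inner adjustment, it also lifts α along the last coordinate E → X. To see this, note that the two maps $\Pi_E\to\Pi_Y$ to be compared lie over $G_k$ and agree on $\Delta_{n+1}$, and that $\Delta_{n+1}$ maps onto the centre-free group $\Delta_Y$.

The divisor $S_m$ is a k-point of B, and it defines a section $s:G_k\to\Pi_B$. We show by Tamagawa's counting argument [T] that $s'=\alpha_B\circ s$ also comes from a point.

Let $N\subset\Delta_n$ be open and normal in $\Pi_B$. The subgroup $N\,s(G_k)$ defines a geometrically connected finite étale cover $Z_N\to B$ with a k-point. Its image under $\alpha_B$ defines a cover $Z'_N\to B'$. By (7) and Shapiro's lemma, these two smooth n-dimensional varieties have isomorphic ℓ-adic cohomology as $G_k$-modules. By Poincaré duality and the trace formula,
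$$|Z'_N(k)|=|Z_N(k)|>0 .$$
The inverse limit of the finite sets $Z'_N(k)$ is therefore nonempty. An element of it gives a point $b'\in B'(k)$ with section s′.

The sections s and s′ induce the same homomorphism $G_k\to\mathfrak S_n$. So the n points of the divisor b′ are rational over $k^{(m)}$, and $b'=S'_m$.

The fibres of E → B and E′ → B′ over these two points are $X\setminus S_m$ and $Y\setminus S'_m$. By (a), their geometrically pro-ℓ fundamental groups are the preimages of $s(G_k)$ and $s'(G_k)$. Restricting $\Pi_E\to\Pi_{E'}$ gives the required lift.

**Step 2: passage to the limit.**

The lifts in Step 1 form a nonempty profinite set $\mathcal I_m$, since the groups involved are topologically finitely generated. By (c), each lift preserves cuspidal inertia groups and the degrees of cusps. It therefore descends to an element of $\mathcal I_j$ for $j\le m$. By compactness, $\varprojlim\mathcal I_m$ is nonempty.

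Every closed point of X lies in some $S_m$, and likewise for Y. So an element of this limit is an isomorphism between the geometrically pro-ℓ Galois groups of k(X) and k(Y) that lifts α. By Theorem B, it comes from a field isomorphism. Restricting to the maximal unramified subextensions gives an isomorphism $\tilde X\to\tilde Y$ inducing α. ∎

## 7. Proof of Theorem A

For an open subgroup $N\subset\Delta_U$ that is normal in $\Pi_U$, let $X_N$ be the smooth compactification of the corresponding cover of $U_{\bar k}$. Let $Y_N$ be the curve attached in the same way to α(N).

We consider only those N for which $X_N$ has genus at least 2 and, if k is infinite, cannot be defined over $\bar{\mathbf F}_p$. All sufficiently small N qualify. The genus condition follows from the Hurwitz formula, because $\Delta_U$ and its cuspidal inertia groups are infinite. For the second condition, take N so small that every cusp ramifies. If $X_N$ were defined over $\bar{\mathbf F}_p$, so would be its automorphisms, its quotient by $\Delta_U/N$, and the branch locus. Then $U_{\bar k}$ would be defined over $\bar{\mathbf F}_p$.

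Let $T(X_N)$ be the ℓ-adic Tate module of the Jacobian of $X_N$. It is a quotient of N. We will see in both cases below that α induces an isomorphism
$$\alpha_N:T(X_N)\to T(Y_N).$$
Call an exponent e *good for N* if some isomorphism of schemes $\beta_N:X_N\to Y_N$ over $\mathrm{Fr}^e$ induces $\alpha_N$. Here $e\in\hat{\mathbf Z}$ if k is finite, and $e\in\mathbf Z$ otherwise.

### Reduction to a common exponent

The $\bar k$-automorphisms of a curve of genus at least 2 act faithfully on its Tate module. So $\beta_N$ is determined by e. For the same reason,
$$\beta_N\,g=\alpha(g)\,\beta_N\qquad(g\in\Pi_U),$$
since both sides lie over the same automorphism of $\bar k$ and induce the same map of Tate modules.

Hence, for $N\subset N_1$, the map $\beta_N$ descends to an isomorphism $X_{N_1}\to Y_{N_1}$. This induces $\alpha_{N_1}$, because $T(X_N)\to T(X_{N_1})$ has finite cokernel. So an exponent that is good for N is good for $N_1$.

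Suppose one e is good for all N. Then the $\beta_N$ give an α-equivariant isomorphism $\varprojlim X_N\to\varprojlim Y_N$. The cusps are the closed points with nontrivial stabilizer in the geometric group, so this restricts to the required $\beta:\tilde U\to\tilde V$. Conversely, any β as in the theorem induces such maps $\beta_N$, so it is determined by e. It remains to find e.

### The case of finite k

Choose a section $s:G_k\to\Pi_U$. The subgroup $N\,s(G_k)$ and its image under α define models of $X_N$ and $Y_N$ over k. By (c), α induces an isomorphism over $G_k$ between the geometrically pro-ℓ fundamental groups of these proper curves. So $\alpha_N$ is defined, and Proposition 6.1 gives a good exponent for N.

The set of good exponents is closed in $\hat{\mathbf Z}$. Indeed, let $|k|=p^r$ and let $e_0$ be good, with isomorphism $\beta_N$. The isomorphisms with exponent in $e_0+r\hat{\mathbf Z}$ are the maps $\beta_N\,\gamma\,s(\tau)$, where $\tau\in G_k$ and γ lies in the finite group $\mathrm{Aut}_{\bar k}(X_N)$. Such a map induces $\alpha_N$ exactly when $\gamma\,s(\tau)$ acts trivially on $T(X_N)$. This is a closed condition on τ, and there are only finitely many classes modulo r.

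By compactness, some e is good for all N.

### The case of infinite k

We follow Stix's specialization method [S]. The next lemma is due to him; we include a proof.

**Lemma 7.1.** *Let S and M be schemes of finite type over $\mathbf F_p$, with S integral of dimension d > 0. Suppose the morphisms u, v: S → M send each closed point to the same closed point. Then, on a dense open subset of S, one of them is the composite of the other with a power of the absolute Frobenius.*

*Proof.* Shrinking, we may assume that S and M are affine. For $x\in S(\mathbf F_{p^n})$, the points u(x) and v(x) are Galois conjugate. So for some $0\le j\le n/2$ we have $u(x)=\mathrm{Fr}^jv(x)$ or $v(x)=\mathrm{Fr}^ju(x)$.

Suppose none of these equations holds identically. Then each confines x to a hypersurface section of S of degree $O(p^j)$, which has $O(p^jp^{n(d-1)})$ points over $\mathbf F_{p^n}$. Summing over j gives $|S(\mathbf F_{p^n})|=O(p^{n(d-1/2)})$. This contradicts the Lang–Weil estimate for large and sufficiently divisible n. ∎

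Fix N and $m\ge2$. Choose an open subgroup $H\subset\Pi_U$ with $H\cap\Delta_U=N$ that acts trivially on $N^{\rm ab}/\ell^m$. Then H and α(H) define curves over a finite extension k′ of k. Spread them out over a smooth integral $\mathbf F_p$-scheme S with function field k′, as complements of étale divisors in smooth proper curves.

By Grothendieck's specialization theorem, the geometric pro-ℓ fundamental groups of the fibres are identified with those of the generic fibres, compatibly with cuspidal inertia. The outer Galois actions factor through $\pi_1(S)$. These groups have trivial centre. So at every closed point $x\in S$, α gives an isomorphism over $G_{k(x)}$ between the geometrically pro-ℓ fundamental groups of the two fibres.

By the finite field case, $\alpha_N$ is defined, and at every such x it is induced by an isomorphism of schemes between the compactified geometric fibres.

Let M be the fine moduli scheme over $\mathbf F_p$ of curves of the genus of $X_N$, equipped with a basis of the $\ell^m$-torsion of the Jacobian. A basis of $T(X_N)/\ell^m$ and its image under $\alpha_N$ define morphisms u, v: S → M. By the preceding paragraph, they agree on closed points. Lemma 7.1 now gives an integer e and an isomorphism $X_N\to Y_N$ over $\mathrm{Fr}^e$ that induces $\alpha_N$ modulo $\ell^m$.

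There is only one integer e for which $X_N$ and $Y_N$ are isomorphic over $\mathrm{Fr}^e$. Otherwise the moduli point of $X_N$ would be fixed by a nonzero power of Frobenius, and $X_N$ would be defined over $\bar{\mathbf F}_p$. So e does not depend on m. There are only finitely many isomorphisms over $\mathrm{Fr}^e$, so one of them works for all m and induces $\alpha_N$.

Thus each N has exactly one good exponent. Passing to intersections shows that it is the same for all N. This proves Theorem A. ∎
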